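\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,times}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{ex}{Example}[section]
\newtheorem{re}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ret}{Re}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}

\title{Localization in Quantum Wires without\\ Time Reversal Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a square lattice of quantum wires with random lengths and random magnetic
fluxes, rolled up to a cylinder of circumference $W$. The S-matrices at the vertices are
independent and identically distributed, and their law is non-degenerate and has the
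symmetry of the square. We prove that the mean Landauer conductance decays exponentially
along the cylinder, with a localization length of at most $\mathrm{const}\cdot W^{8}$.
The result covers the Chalker--Coddington model of the quantum Hall transition for all
values of its parameter, the critical one included. For that model no polynomial bound was
known. We also show that the localization length either stays bounded as $W\to\infty$ or
is at least $\mathrm{const}\cdot W/\log W$, and that the second case occurs at the
self-dual point of the Chalker--Coddington model. The proofs rest on the generalized star
product, Parseval's identity and a reflection argument.
\end{abstract}

\section{Introduction}

A long disordered wire is an insulator. Its conductance decays exponentially on a scale
$\xi$, the localization length, and Thouless \cite{Thouless} predicted that $\xi$ grows at
most in proportion to the cross section. Much of what physicists know about two dimensional
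disordered systems comes from the dependence of $\xi=\xi_W$ on the circumference $W$ of a
cylinder. The best known example is the network model of Chalker and Coddington \cite{CC}
for the integer quantum Hall effect. Numerically, $\xi_W$ stays bounded in this model
except at one self-dual value of the parameter, where it is proportional to $W$ (see the
review \cite{KOK}).

Such networks are quantum wires in the sense of Kostrykin and Schrader \cite{KS}. These
authors computed the S-matrix of an arbitrary finite graph, proved its unitarity and
introduced a generalized star product to compose S-matrices of subgraphs (see also
\cite{KS2}). They proposed to apply this to the conductance of lattices with random
S-matrices at the sites, and they singled out non-real boundary conditions as a
description of magnetic fields (see also \cite{KS3}). The present article takes up this
problem.

Rigorous upper bounds on $\xi_W$ have been hard to obtain. For the Chalker--Coddington
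model Asch, Bourget and Joye proved that $\xi_W$ is finite \cite{ABJ1}, and that the planar
model is localized far from the transition \cite{ABJ2}. The latter result belongs to the
regime of strong disorder, which is treated for general graphs in \cite{JSW}. For the
Anderson model on a strip, the bounds of Bourgain \cite{Bourgain} and of Binder, Goldstein
and Voda \cite{BGV} are essentially exponential in $W$. Polynomial bounds, by now sharp,
hold for band matrices and block models \cite{Schenker,Drogin,Yin}, where all sites of a
cross section are coupled directly. Recently pure point spectrum has been proved for the
planar Anderson model \cite{OpenAI}. That proof uses the symmetry of the S-matrix in an
essential way, and it does not apply in a magnetic field. To our knowledge no polynomial
bound on $\xi_W$ was available for a nearest neighbour model with broken time reversal
symmetry outside the regimes of planar localization.

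Our main result, Theorem \ref{main}, is the bound $\xi_W\le\mathrm{const}\cdot W^8$ for a
class of such models. It contains the Chalker--Coddington model, the lattice with
Haar distributed vertex S-matrices, and the lattice with Kirchhoff conditions and random
fluxes. No strong disorder is needed. We complement it by a dichotomy: either the planar
lattice is exponentially localized and $\xi_W$ is bounded, or
$\xi_W\ge\mathrm{const}\cdot W/\log W$. At the self-dual point of the Chalker--Coddington
model this gives
\[
 c\,\frac{W}{\log W}\;\le\;\xi_W\;\le\;C\,W^{8}.
\]

The idea is as follows. Averaged over the phases, attaching a further piece to a wire can
only lower its conductance. The loss is at least the current which leaves the old wire,
turns round in the new piece, and is transmitted back. With time reversal symmetry, the
points where current leaves the old wire are also the points where it can be transmitted
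back, and a single reflection suffices. In a magnetic field these points may be far apart.
We show that a lattice which conducts at all on the scale $W$ permits a U-turn between any
two prescribed points, with a probability that is polynomial in $W$.

Our geometric constructions adapt the decomposition of self-avoiding walks at an extreme
point, due to Hammersley and Welsh \cite{HW}, to mean transmission probabilities. The
closest precedent for the main theorem is Li's polynomial bound \cite{Li} for the classical
Lorentz mirror model on a cylinder. Averaging the star product over a common phase, combined
with the weak type estimate of \cite{AENSS}, is also a tool in \cite{OpenAI}.

The plan of the article is the following. Section 2 introduces the model and treats real
boundary conditions, where the argument is short and gives a linear bound. Section 3
contains the magnetic case and the main theorem. Section 4 is devoted to the dichotomy and
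to the self-dual point. Section 5 lists what remains open. An analytic estimate is proved
in Appendix A.

\section{The Lattice of Wires and Real Boundary Conditions}

We work on the lattice $\Z^2$ or on the cylinder $\Z\times\Z_W$, where $\Z_W=\Z/W\Z$ and
$W\ge12$. Each edge $e$ is a wire of length $\ell_e$, along which a vector potential has
line integral $\alpha_e$. An oriented edge will be called a link. At a fixed energy $E>0$
a wave travelling along a link $c$ over $e$ is multiplied by
\[
 d_c=\exp\bigl(i(\sqrt E\,\ell_e\pm\alpha_e)\bigr),
\]
where the sign depends on the orientation. The boundary conditions at a vertex $v$ enter
only through its unitary $4\times4$ S-matrix $S_v$ \cite[Theorem 2.1]{KS}, whose rows and
columns are labelled by the four directions.

Throughout, the $S_v$ are independent and identically distributed, they are independent of
the $d_c$, and
\[
 \kappa=\min_{i,j}\E|(S_v)_{ij}|^2>0 .
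\]
We distinguish two cases.

\emph{Case R.} The boundary conditions are real, so that $S_v=S_v^T$, and $\alpha_e=0$. The
numbers $\sqrt E\,\ell_e$ are independent and uniformly distributed modulo $2\pi$.

\emph{Case M.} All $\sqrt E\,\ell_e$ and $\alpha_e$ are independent and uniformly distributed
modulo $2\pi$. Then the $d_c$ of all links are independent and uniform on the unit circle.

For a finite set $\Lambda$ of vertices let $\In(\Lambda)$ and $\Out(\Lambda)$ be the sets of
links entering and leaving $\Lambda$. We keep all wires between vertices of $\Lambda$ and
replace the wires to the outside by half lines. The S-matrix $S^\Lambda$ of this graph is
unitary \cite[Theorem 3.3]{KS}. Its element $S^\Lambda_{ba}$ is the amplitude from
$a\in\In(\Lambda)$ to $b\in\Out(\Lambda)$. We put
\[
 \tau_\Lambda(a,b)=\E|S^\Lambda_{ba}|^2,\qquad
 \tau_\Lambda(A,B)=\sum_{a\in A}\sum_{b\in B}\tau_\Lambda(a,b),
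\]
with the convention that $\tau_\Lambda(a,b)=0$ unless $a\in\In(\Lambda)$ and
$b\in\Out(\Lambda)$. Unitarity gives Kirchhoff's rule
\begin{equation}\label{kirch}
 \tau_\Lambda(a,\Out(\Lambda))=\tau_\Lambda(\In(\Lambda),b)=1,
 \qquad a\in\In(\Lambda),\ b\in\Out(\Lambda).
\end{equation}
Intervals $[p,q]$ consist of integers. The Landauer conductance $g_L$ of the ring
$[1,L]\times\Z_W$ is the sum of $|S_{ba}|^2$ over all $a$ entering on the left and all $b$
leaving on the right. It satisfies $0\le g_L\le W$.

Let $\Lambda$ be the disjoint union of $\Lambda_1$ and $\Lambda_2$, with S-matrices $S^1$
and $S^2$. Let $C$ be the set of links from $\Lambda_1$ to $\Lambda_2$ and $C'$ the set of
links from $\Lambda_2$ to $\Lambda_1$. Put $F=C\cup C'$, $M=S^1\oplus S^2$ and
$D=\mathrm{diag}(d_c)_{c\in F}$. Eliminating the amplitudes on $F$ gives the generalized
star product
\begin{equation}\label{star}
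 S^\Lambda_{ba}=M_{ba}+M_{bF}\,D(\1-M_{FF}D)^{-1}M_{Fa}.
\end{equation}
The inverse exists almost surely, since its determinant is a nonzero polynomial in the
phases. The matrices $S^1$, $S^2$ and $D$ are independent. We write $\E_D$ for the average
over $D$, and we keep this notation in all lemmas on decompositions of $\Lambda$.

\begin{lem}\label{parseval}
Let $a\in\In(\Lambda)\cap\In(\Lambda_1)$ and $b\in\Out(\Lambda)$.

(i) If $b\in\Out(\Lambda_1)$, then $\E_DS^\Lambda_{ba}=S^1_{ba}$ and
\[
 \E_D|S^\Lambda_{ba}|^2\ge|S^1_{ba}|^2+\sum_{(c,c')}|S^1_{bc'}\,S^2_{c'c}\,S^1_{ca}|^2 .
\]
In Case M the sum runs over $C\times C'$. In Case R it runs over the pairs in $C\times C'$
which lie over the same edge.

(ii) If $b\in\Out(\Lambda_2)$, then $\E_DS^\Lambda_{ba}=0$ and
$\E_D|S^\Lambda_{ba}|^2\ge\sum_{c\in C}|S^2_{bc}\,S^1_{ca}|^2$.
\end{lem}
Proof: Regard the independent phases in $D$ as complex variables. If all of them have
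modulus less than one, the inverse in \eqref{star} exists. The resulting matrix is then a
contraction, because $M$ conserves the current and the links in $F$ can only reduce it.
So \eqref{star} is a bounded holomorphic function on the polydisc, and its Taylor
coefficients are the Fourier coefficients of its boundary values.

The Neumann series is a sum over sequences of links which start in $C$ and alternate
between $C$ and $C'$. In (i) the constant term is $S^1_{ba}$. For each of the pairs listed,
the monomial $d_cd_{c'}$ comes from exactly one sequence, and its coefficient is
$S^1_{bc'}S^2_{c'c}S^1_{ca}$. In (ii) there is no constant term, and the coefficient of
$d_c$ is $S^2_{bc}S^1_{ca}$. Parseval's identity gives both inequalities.\qed

\medskip
The lattice structure played no role in this proof. The lemma holds for any collection of
unitary scatterers joined by links with independent uniform phases.

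By (i), $\tau_\Lambda(a,b)$ cannot decrease when $\Lambda$ is enlarged, as long as $a$ and
$b$ remain external. In particular $\E g_1\ge\kappa W$. By (ii) and translation invariance
around the cylinder, $\E g_{L+L'}\ge\E g_L\,\E g_{L'}/W$. Fekete's lemma therefore allows us
to define the localization length by
\begin{equation}\label{xi}
 \frac1{\xi_W}=-\lim_{L\to\infty}\frac1L\log\E g_L=\inf_{L\ge1}\frac1L\log\frac W{\E g_L}.
\end{equation}
By the Borel--Cantelli lemma $\limsup L^{-1}\log g_L\le-1/\xi_W$ almost surely. Thus an
upper bound on $\xi_W$ also controls the conductance of a typical sample.

Next we quantify the loss of conductance caused by lengthening the wire. Take
$\Lambda_1=[1,L]\times\Z_W$ and $\Lambda_2=[L+1,L+L']\times\Z_W$. Let $A$ and $A'$ be the
links entering and leaving $\Lambda_1$ on the left, and put
\[
 p(c)=\sum_{a\in A}|S^1_{ca}|^2\quad(c\in C),\qquad
 p'(c')=\sum_{b\in A'}|S^1_{bc'}|^2\quad(c'\in C').
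\]

\begin{lem}\label{loss}
One has $\sum_cp(c)=\sum_{c'}p'(c')=g_L$ and
\[
 \E g_{L+L'}\le\E g_L-\sum_{(c,c')}\tau_{\Lambda_2}(c,c')\,\E\bigl[p(c)\,p'(c')\bigr],
\]
with the sum as in Lemma \ref{parseval}(i). In particular $\E g_L$ is non-increasing in $L$.
\end{lem}
Proof: Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. By unitarity both sums equal
$W-\|S^1_{A'A}\|_2^2=g_L$, and likewise $g_{L+L'}=W-\|S^\Lambda_{A'A}\|_2^2$. Now sum
Lemma \ref{parseval}(i) over $a\in A$ and $b\in A'$, and use the independence of $S^1$ and
$S^2$.\qed

\medskip
Once the conductance is small, it decays exponentially. From now on
\[
 \delta=(16e)^{-4}.
\]

\begin{lem}\label{series}
For any decomposition $\Lambda=\Lambda_1\cup\Lambda_2$ and any sets
$A\subset\In(\Lambda)\cap\In(\Lambda_1)$ and $B\subset\Out(\Lambda)\cap\Out(\Lambda_2)$,
\begin{equation}\label{ser}
 \E\|S^\Lambda_{BA}\|_2^{1/2}\le16\;\E\|S^1_{CA}\|_2^{1/2}\;\E\|S^2_{BC}\|_2^{1/2}.
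\end{equation}
If $\E g_{L_0}\le\delta$ for some $L_0$, then $\E g_L\le We^{1-L/L_0}$ for all $L$, and hence
$\xi_W\le L_0$.
\end{lem}
Proof: Let $D_C$ and $D_{C'}$ be the two blocks of $D$. Formula \eqref{star} reads
\[
 S^\Lambda_{BA}=S^2_{BC}D_C(\1-R)^{-1}S^1_{CA},\qquad R=S^1_{CC'}D_{C'}S^2_{C'C}D_C,
\]
and $R$ is a contraction. Multiplying $D$ by an independent uniform phase $\zeta$ does not
change its law, and it replaces $R$ by $\zeta^2R$. Averaging over $\zeta$ by means of
\eqref{weak} in Appendix A gives \eqref{ser}.

Thus the sequence $16\,\E g_L^{1/4}$ is submultiplicative. At $L=L_0$ it is at most
$16\delta^{1/4}=1/e$. For $k=\lfloor L/L_0\rfloor\ge1$ we get
$\E g_L\le\E g_{kL_0}\le W^{3/4}\E g_{kL_0}^{1/4}\le We^{-k}$. For $k=0$ use $g_L\le W$.\qed

\medskip
For real boundary conditions these lemmas already give Ohm's law as an upper bound, and a
localization length of the order predicted by Thouless.

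\begin{theo}\label{real}
In Case R one has $\E g_L\le W/(\kappa L)$ and $\xi_W\le\lceil W/(\kappa\delta)\rceil$.
\end{theo}
Proof: Apply Lemma \ref{loss} with $L'=1$. Let $c$ and $c'$ lie over the same edge. Then
$\tau_{\Lambda_2}(c,c')\ge\kappa$. Moreover $p'(c')=p(c)$, because real boundary conditions
give a symmetric S-matrix \cite[Corollary 3.2]{KS}. By the Schwarz inequality
\[
 \E g_{L+1}\le\E g_L-\kappa\,\E\sum_cp(c)^2\le\E g_L-\frac\kappa W(\E g_L)^2 .
\]
Hence $1/\E g_L$ increases by at least $\kappa/W$ at each step, starting from
$1/\E g_1\ge1/W$. The second claim follows from Lemma \ref{series}.\qed

\section{Lattices with Magnetic Fluxes}

For the rest of the article we are in Case M. The functions $p$ and $p'$ still have the same
sum, but they may now be concentrated at opposite sides of the cylinder. We therefore need a
lower bound on $\tau_{\Lambda_2}(c,c')$ for all pairs $(c,c')$. Here the symmetry of the
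lattice enters.

\medskip
\noindent\underline{\textit{Condition S}}: Let $D_1$ and $D_2$ be diagonal $4\times4$
matrices with independent uniform phases, independent of $S_v$. The law of $D_1S_vD_2$ is
invariant under $S\mapsto\Pi S\Pi^{-1}$ and under $S\mapsto\Sigma S^T\Sigma$. Here $\Pi$
permutes the four directions by a quarter turn, and $\Sigma$ exchanges up and down.

\medskip
We assume this condition from now on. The factors $D_1$ and $D_2$ can be absorbed into the
$d_c$ or into phases of the external lines, so they do not affect $\tau_\Lambda$. It follows
that on $\Z^2$ the function $\tau$ is invariant under translations and quarter turns.
Transposing all $S_v$ and exchanging the phases of opposite links transposes $S^\Lambda$.
Hence for any reflection $\vartheta$ of $\Z^2$ in a horizontal or vertical line
\begin{equation}\label{refl}
 \tau_{\vartheta\Lambda}(\overline{\vartheta b},\overline{\vartheta a})=\tau_\Lambda(a,b),
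\end{equation}
where the bar reverses a link. This combination of a reflection with time reversal is
compatible with a magnetic field and with a Hall effect.

\begin{ex}
Kirchhoff conditions give $(S_v)_{ij}=\frac12-\delta_{ij}$. Haar measure on $\mathsf U(4)$
is another admissible law. In both cases Condition S holds and $\kappa=1/4$. If instead the
two wires cross freely at each vertex, then Condition S holds, but $\kappa=0$ and $g_L=W$.
\end{ex}

\begin{ex}\label{cc}
(The Chalker--Coddington model.) Call the points of a second copy of $\Z^2$ nodes. Orient its
edges so that the face with lower left corner $(i,j)$ is encircled counterclockwise if $i+j$
is even, and clockwise otherwise. Each of these links carries an independent uniform phase.
At each node a unitary $2\times2$ matrix scatters the two incoming links into the two
outgoing ones. The amplitude has modulus $t$ for a left turn and $r$ for a right turn, where
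$t,r>0$ and $t^2+r^2=1$. These moduli fix the matrix up to diagonal phases on both sides.

Combine the four nodes of each face with $i$ and $j$ even into a single vertex. Neighbouring
vertices are then joined by two links of opposite directions, so we obtain a lattice in Case
M. The matrix $S_v$ depends on the four phases inside the vertex. A quarter turn, and also a
reflection followed by the reversal of all links, preserve the orientations and map left
turns to left turns. So Condition S holds. Every link entering a vertex is joined to every
link leaving it by a path through at most four distinct nodes. Lemma \ref{parseval} then gives
$\kappa\ge\min(t,r)^8$. Our cylinder has a circumference of $2W$ nodes.
\end{ex}

Although the waves interfere, the numbers $\tau_\Lambda(a,b)$ obey four rules which are
familiar for random paths.

\begin{lem}\label{rules}
Let $\Lambda=\Lambda_1\cup\Lambda_2$ as before, $A\subset\In(\Lambda)$ and
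$B\subset\Out(\Lambda)$. Then
\begin{align}
 \tau_\Lambda(A,B)&\ge\tau_{\Lambda_1}(A,B),\label{r1}\\
 \tau_\Lambda(A,B)&\ge\sum_{c\in C}\tau_{\Lambda_1}(A,c)\,\tau_{\Lambda_2}(c,B),\label{r2}\\
 \tau_\Lambda(A,B)&\le\tau_{\Lambda_1}(A,B)+\tau_{\Lambda_1}(A,C)
   \quad\text{if }A\subset\In(\Lambda_1),\label{r3}\\
 \tau_\Lambda(A,B)&\le\tau_{\Lambda_1}(A,B)+\tau_{\Lambda_1}(C',B)
   \quad\text{if }B\subset\Out(\Lambda_1).\label{r4}
\end{align}
\end{lem}
Proof: The first two rules follow from Lemma \ref{parseval}. For \eqref{r3} let $a\in A$ and
$B^c=\Out(\Lambda)\setminus B$. By \eqref{kirch} and \eqref{r1},
\[
 \tau_\Lambda(a,B)=1-\tau_\Lambda(a,B^c)\le1-\tau_{\Lambda_1}(a,B^c)
 =\tau_{\Lambda_1}(a,B)+\tau_{\Lambda_1}(a,C).
\]
Rule \eqref{r4} is obtained in the same way from the second identity in \eqref{kirch}.\qed

\medskip
The next three lemmas concern rectangles in $\Z^2$. Let $a_y$ be the link from $(0,y)$ to
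$(1,y)$, and let $b_y$ be the opposite link. As a first argument of $\tau$, the words left,
right, top and bottom denote the links entering a rectangle through that side. As a second
argument they denote the links leaving it. We introduce
\begin{align*}
 H_n&=[1,n]\times[-n,n],&
 \eps_n&=\tau_{H_n}(a_0,\ \text{right}\cup\text{top}\cup\text{bottom}),\\
 Q_n&=[1,2n+1]\times[1,n],&
 V_n&=\tau_{Q_n}(\text{bottom},\text{top}).
\end{align*}
Thus $\eps_n$ is the probability that a wave entering a half plane gets to distance $n$, and
$V_n$ is the mean conductance of a rectangle in its short direction.

\begin{lem}\label{cross}
$V_n\ge\eps_n/3$.
\end{lem}
Proof: One of the three sides contributes at least $\eps_n/3$. If it is the right side, a
quarter turn maps $H_n$ to a translate of $Q_n$ and proves the claim. If it is the top, apply
\eqref{r4} with $\Lambda=H_n$ and $\Lambda_1=[1,n]\times[1,n]$. Since $a_0$ does not enter
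$\Lambda_1$, we get $\tau_{\Lambda_1}(\text{bottom},\text{top})\ge\eps_n/3$, and \eqref{r1}
applies. If it is the bottom, use the lower part of $H_n$ and then a half turn.\qed

\medskip
A wave which crosses a rectangle can also be made to turn a corner, in either direction.

\begin{lem}\label{corner}
Let $n\ge2$, $h=\lfloor n/2\rfloor$ and $0\le m\le h$. Put
$B_m^+=[1,2n+1]\times[-h,m]$ and $B_m^-=[1,2n+1]\times[-m,h]$. Then
\[
 \min\bigl\{\tau_{B_m^+}(a_0,\mathrm{top}),\ \tau_{B_m^-}(a_0,\mathrm{bottom})\bigr\}
 \ge\frac{\kappa V_n}{n(2n+1)}.
\]
\end{lem}
Proof: Enumerate the $N=n(2n+1)$ vertices of $Q_n$ column by column from right to left, and
let $\Gamma_k$ consist of the first $k$ of them. Let $A$ be the links entering $Q_n$ at the
bottom and $B$ those leaving it at the top. As $k$ goes from $0$ to $N$, the number
$\tau_{\Gamma_k}(A,B)$ goes from $0$ to $V_n$. So for some $k$
\begin{equation}\label{jump}
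 \tau_{\Gamma_k}(A,B)-\tau_{\Gamma_{k-1}}(A,B)\ge V_n/N.
\end{equation}
Let $v=(x,y)$ be the $k$-th vertex. Then $\Gamma_k$ is contained in the rectangle
$Q=[x,2n+1]\times[1,n]$, and $v$ lies on the left side of $Q$.

Suppose first that $y\le\lceil n/2\rceil$. Then $v$ is not in the top row. By \eqref{r4} and
\eqref{jump}, the links from $v$ to $\Gamma_{k-1}$ send a total of at least $V_n/N$ through$\Gamma_{k-1}$ to $B$. Let $a$ be the link entering $v$ from the left. Rule \eqref{r2} for
$\{v\}\cup\Gamma_{k-1}$, followed by \eqref{r1}, gives
\begin{equation}\label{up}
 \tau_Q(a,\text{top})\ge\kappa V_n/N.
\end{equation}
Suppose next that $y>\lceil n/2\rceil$. Then $v$ is not in the bottom row. By \eqref{r3} and
\eqref{jump}, the set $A$ sends at least $V_n/N$ through $\Gamma_{k-1}$ to the links entering
$v$. As before we get $\tau_Q(\text{bottom},b)\ge\kappa V_n/N$, where $b$ leaves $v$ to the
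left. Apply \eqref{refl} with the reflection of $Q$ in its horizontal axis. This gives
\eqref{up} again, now for a link $a$ at height $n+1-y\le\lceil n/2\rceil$.

In both cases $Q$ has at least $h$ rows above $a$ and at most $h$ rows below it. Translate $a$
to $a_0$. By \eqref{r1} we may enlarge the rectangle downwards to the row $-h$ and to the
right up to the column $2n+1$. By \eqref{r3} we may then lower its top to the row $m$. This
proves the bound for $B_m^+$.

A half turn shows that $V_n=\tau_{Q_n}(\text{top},\text{bottom})$. The same argument, with the
same enumeration and with up and down interchanged, gives the bound for $B_m^-$.\qed

\medskip
Joining a corner to its mirror image produces a U-turn with prescribed end points. The
restriction to $h$ rows in Lemma \ref{corner} is what will make the U-turn fit on the cylinder.

\begin{lem}\label{uturn}
Let $n\ge4$ and $|j|\le n+2$. There is an interval $I$ of at most $2n+2$ integers such that
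\[
 \tau_{[1,2n+2]\times I}(a_0,b_j)\ge\frac{\kappa^6\,\eps_n^2}{3(2n+1)^5}.
\]
\end{lem}
Proof: For $j=0$ the single vertex $(1,0)$ gives the lower bound $\kappa$. We treat $j>0$. For
$j<0$ one uses $B_m^-$ in place of $B_m^+$.

Let $2m+1$ be the largest odd number not exceeding $\min(j,2h+1)$. Then $0\le m\le h$. Since
$2h+1\ge n$, we also have $0\le j-(2m+1)\le2$. Let $B'$ be the image of $B_m^+$ under the
reflection in the line $y=m+\frac12$. The two rectangles are disjoint, and their union is
\[
 U=[1,2n+1]\times I,\qquad I=[-h,2m+1+h].
\]
The interval $I$ has at most $4h+2\le2n+2$ elements, and it contains $j$ because $h\ge2$.

The reflection followed by reversal fixes each of the $2n+1$ links $c$ from $B_m^+$ to $B'$,
and it maps $a_0$ to $b_{2m+1}$. So \eqref{refl} gives
$\tau_{B'}(c,b_{2m+1})=\tau_{B_m^+}(a_0,c)$. By \eqref{r2}, the Schwarz inequality and
Lemmas \ref{corner} and \ref{cross},
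\[
 \tau_U(a_0,b_{2m+1})\ge\sum_c\tau_{B_m^+}(a_0,c)^2
 \ge\frac1{2n+1}\Bigl(\frac{\kappa\,\eps_n}{3n(2n+1)}\Bigr)^2
 \ge\frac{\kappa^2\eps_n^2}{3(2n+1)^5}.
\]
Now shift $U$ one step to the right. Precede it by the vertex $(1,0)$, and let it be followed
by the vertices $(1,2m+1),\dots,(1,j)$. These are at most four distinct new vertices. By
\eqref{r2} each of them costs at most a factor $\kappa$. Rule \eqref{r1} completes the
proof.\qed

\medskip
We can now state the main theorem.

\begin{theo}\label{main}
Assume Case M and Condition S. There is an absolute constant $C_0$ such that for all $W\ge12$
and all $L\ge1$
\[
 \E g_L\le W\exp\Bigl(1-\frac{\kappa^6L}{C_0W^8}\Bigr).
\]
In particular $\xi_W\le C_0\kappa^{-6}W^8$.
\end{theo}
Proof: Put $C_0=5\delta^{-3}$. By Lemma \ref{series} it suffices to find
$L_0\le C_0\kappa^{-6}W^8$ with $\E g_{L_0}\le\delta$. Let $n=\lfloor W/2\rfloor-2\ge4$. A
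rectangle with fewer than $W$ rows has the same $\tau$ on the cylinder as in the plane. As
$2n+2\le W-2$, this applies to $H_n$ and to the rectangles of Lemma \ref{uturn}.

Suppose that $\eps_n\le\delta/W$. Apply \eqref{r3} to the ring $[1,n]\times\Z_W$ and its subset
$H_n$. It shows that $a_0$ sends at most $\eps_n$ to the right end of the ring. By translation
invariance $\E g_n\le W\eps_n\le\delta$, and we take $L_0=n$.

Suppose that $\eps_n>\delta/W$. Every residue modulo $W$ has a representative $j$ with
$|j|\le n+2$. By Lemma \ref{uturn}, rule \eqref{r1} and translation invariance,
\[
 \tau_{[1,W]\times\Z_W}(a_y,b_{y'})\ge K:=\frac{\kappa^6\delta^2}{3W^7}
 \qquad\text{for all }y,y'\in\Z_W .
\]
Lemma \ref{loss} with $L'=W$ now gives
\[
 \E g_{L+W}\le\E g_L-K\,\E\Bigl[\sum_cp(c)\sum_{c'}p'(c')\Bigr]\le\E g_L-K(\E g_L)^2 .
\]
So $1/\E g_L$ increases by at least $K$ whenever $L$ increases by $W$, and
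$\E g_{(k+1)W}\le1/(kK)$. Choose $k=\lceil1/(K\delta)\rceil$ and $L_0=(k+1)W$. Then
$\E g_{L_0}\le\delta$ and $L_0\le5\kappa^{-6}\delta^{-3}W^8$.\qed

\begin{re}
The Chalker--Coddington model has transfer matrices. If $e^{\pm x_i}$ are the singular values
of the transfer matrix of the ring, then $g_L=\sum_i\cosh^{-2}x_i$ (see e.g.\ \cite{Beenakker}).
Theorem \ref{main} therefore shows that the smallest positive Lyapunov exponent, per two
columns of nodes, is at least $\mathrm{const}\cdot\min(t,r)^{48}\,W^{-8}$. Its strict
positivity was proved in \cite{ABJ1}.
\end{re}

\section{The Planar Lattice and the Self-Dual Point}

We now show that a power of $W$ in Theorem \ref{main} cannot be avoided, unless the planar
lattice is localized. For $a\in\In(\Lambda)$ and $b\in\Out(\Lambda)$ let $|a-b|$ be the
distance, in the maximum norm, between their end points in $\Lambda$. The first part of the
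next proof is a finite volume criterion in the manner of \cite{ASFH}.

\begin{theo}\label{dich}
Assume Case M and Condition S. Exactly one of the following holds.

(a) There is an $n$ such that $\tau_\Lambda(a,b)\le e^{1-|a-b|/(n+1)}$ for all finite
$\Lambda\subset\Z^2$, and $\xi_W\le n+1$ for all $W\ge2n+2$.

(b) With an absolute constant $c>0$ one has $\xi_W\ge cW/\log W$ for all $W\ge12$.

\noindent In case (b) the reflection from a half plane decays at most like a power. Namely,
for every $j$ there is a finite $\Lambda\subset\{x\ge1\}$ with
$\tau_\Lambda(a_0,b_j)\ge c\kappa^6(1+|j|)^{-15}$.
\end{theo}
Proof: Clearly (a) and (b) exclude each other. Assume first that
\begin{equation}\label{small}
 \eps_n\le\delta(8n+4)^{-5}\qquad\text{for some }n\ge1.
\end{equation}
We work in the plane or on a cylinder with $W\ge2n+2$. Let $\varphi(m)$ be the supremum of
$\E|S^\Lambda_{ba}|^{1/2}$ over all finite $\Lambda$ and all $a,b$ with $|a-b|\ge m$. Then
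$\varphi(m)\le1$. Let $m\ge n+1$, and let $\Lambda_1$ be the intersection of $\Lambda$ with
the square of radius $n$ centred at the end point of $a$. Put
$\Lambda_2=\Lambda\setminus\Lambda_1$. The set $C$ has at most $8n+4$ elements.

For $c\in C$ let $H$ be the copy of $H_n$, suitably turned and translated, for which $\bar c$
plays the role of $a_0$. It does not contain the centre of the square. Links from
$\Lambda_1\setminus H$ can enter $H$ only through its three other sides. Apply \eqref{r4} to
$\Lambda_1$ and its subset $\Lambda_1\cap H$, then \eqref{r1} and \eqref{refl}. This gives
$\tau_{\Lambda_1}(a,c)\le\eps_n$. From \eqref{ser} and H\"older's inequality we obtain
\[
 \E|S^\Lambda_{ba}|^{1/2}\le16\,\tau_{\Lambda_1}(a,C)^{1/4}\sum_{c\in C}\E|S^2_{bc}|^{1/2}
 \le16\,(8n+4)^{5/4}\eps_n^{1/4}\,\varphi(m-n-1).
\]
By \eqref{small} this means $\varphi(m)\le e^{-1}\varphi(m-n-1)$. Since
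$\tau_\Lambda(a,b)\le\varphi(|a-b|)$, statement (a) follows.

Now assume that \eqref{small} fails for every $n$, and take $n=\lfloor W/2\rfloor-2$. After a
quarter turn $Q_n$ fits into the ring of length $n$. By \eqref{r1} and Lemma \ref{cross},
\[
 \E g_n\ge V_n\ge\tfrac13\delta(8n+4)^{-5}.
\]
Inserting $L=n$ into the infimum in \eqref{xi} proves (b). The last assertion is Lemma
\ref{uturn} with $n=\max(4,|j|)$.\qed

\medskip
That a Hall transition forces delocalization is a known mechanism \cite{GKS}. For networks it
can be expressed by the flow of a unitary operator \cite{Kitaev,ABJ3}. We include the short
argument which places the self-dual model in case (b).

\begin{theo}
For the Chalker--Coddington model with $t=r=1/\sqrt2$ there are constants $c,C>0$ such that
\[
 c\,\frac W{\log W}\le\xi_W\le C\,W^8\qquad\text{for all }W\ge12.
\]
\end{theo}
Proof: The upper bound is Theorem \ref{main}. For the lower bound we assume (a) of Theorem
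\ref{dich} and derive a contradiction. Consider the half plane of nodes with non-negative
abscissa, which is a union of vertices of Example \ref{cc}. Label the links crossing its
boundary by their heights. Those of odd height enter, and those of even height leave.

Let $\Lambda$ increase to the half plane. By Lemma \ref{parseval}, for boundary links $a$ and
$b$ the amplitudes $S^\Lambda_{ba}$ form a bounded martingale. Their limits $\rho_{ba}$ define a
contraction $\rho$, which does not depend on the exhaustion, and
\begin{equation}\label{sup}
 \E|\rho_{ba}|^2=\sup_\Lambda\tau_\Lambda(a,b).
\end{equation}
By monotonicity the supremum may be taken over all finite sets of nodes in the half plane. The
uniform exponential bound in (a) and \eqref{kirch} show that each row and each column of $\rho$
has mean square norm one. Since $\rho$ is a contraction, it is almost surely unitary.

For a half-integer $s$ put
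\[
 \nu(s)=\sum_{a<s<b}|\rho_{ba}|^2-\sum_{b<s<a}|\rho_{ba}|^2 .
\]
By (a) both sums have finite expectation. Let $T$ be the block of $\rho$ which maps the
entering links above $s$ to the leaving links above $s$. By unitarity the two sums are
$\tr(\1-TT^\dagger)$ and $\tr(\1-T^\dagger T)$. The nonzero eigenvalues of $TT^\dagger$ and
$T^\dagger T$ coincide, with multiplicities. Hence
$\nu(s)=\dim\Ker T^\dagger-\dim\Ker T$ is an integer.

Again by unitarity, $\nu$ increases by one when $s$ passes an entering link, and it decreases
by one when $s$ passes a leaving link. So $\nu(s+2)=\nu(s)$. The shift by two rows acts
ergodically on the independent phases. Therefore $\nu(\frac12)$ is almost surely a constant
integer.

The reflection in the row of nodes at height $0$ preserves all orientations and exchanges left
turns with right turns. For $t=r$ it therefore preserves \eqref{sup}, and this gives
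$\E\nu(-\frac12)=-\E\nu(\frac12)$. As the link at height $0$ is leaving, we also have
$\nu(\frac12)=\nu(-\frac12)-1$. Thus $\E\nu(\frac12)=-\frac12$, which is not an integer.\qed

\section{Conclusions and Outlook}

We have shown that a cylindrical lattice of quantum wires without time reversal symmetry is
localized on a length which is polynomial in its circumference. This holds whether or not the
planar lattice is localized, and in particular at the self-dual point of the
Chalker--Coddington model. There the localization length lies between two powers of the
circumference.

Two natural goals are not reached here. The first is the true exponent, which at the self-dual
point is expected to be $1$. The exponent $8$ comes from selecting a single link in Theorem
\ref{main} and a single vertex in Lemma \ref{corner}, and from keeping a single excursion in
Lemma \ref{loss}. The second is to prove that the Chalker--Coddington model is in case (a) of
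Theorem \ref{dich} for every $t\ne r$. Our inequalities are monotone in the domain, but we know
of none which is monotone in $t$.

It would also be of interest to remove Condition S and to treat cross sections of higher
dimension. The periodic boundary conditions, on the other hand, should be essential. On a strip
with reflecting walls a quantum Hall phase has two opposite edge currents which couple only by
tunnelling, and one then expects a localization length which is exponential in the width.

\section*{Appendix A}
\renewcommand{\theequation}{A\arabic{equation}}
\setcounter{equation}{0}

In this appendix we prove the estimate used in Lemma \ref{series}. It is a version for the disc
of \cite[Lemma 3.1]{AENSS}. Let $R$ be a contraction on a finite dimensional space, let $X$ and
$Y$ be matrices of compatible sizes, and let $d\zeta$ be the normalized measure on the unit
circle. We claim that
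\begin{equation}\label{weak}
 \int\|X(\1-\zeta R)^{-1}Y\|_2^{1/2}\,d\zeta\le16\,\|X\|_2^{1/2}\|Y\|_2^{1/2}.
\end{equation}

For $v\ne0$ the function $f(\zeta)=\langle v,(\1-\zeta R)^{-1}v\rangle$ has positive real part
in the open disc. Hence $|f|^{1/2}\le\sqrt2\,\Ret f^{1/2}$. The mean value property and Fatou's
lemma give Kolmogorov's inequality $\int|f|^{1/2}d\zeta\le\sqrt2\,\|v\|$. Polarization, applied
first to unit vectors, then yields
\begin{equation}\label{scalar}
 \int|\langle x,(\1-\zeta R)^{-1}y\rangle|^{1/2}d\zeta\le4\sqrt2\,\|x\|^{1/2}\|y\|^{1/2}.
\end{equation}

Let $u$ and $w$ be independent standard complex Gaussian vectors. For a matrix $N$ put
$Z=|\langle u,Nw\rangle|$. Then $\E Z^2=\|N\|_2^2$ and $\E Z^4=2\,\E\|Nw\|^4\le4\|N\|_2^4$. By
H\"older's inequality $\E Z^2\le(\E Z^{1/2})^{4/7}(\E Z^4)^{3/7}$, so that
\[
 \|N\|_2^{1/2}\le2\sqrt2\;\E Z^{1/2}.
\]
Take $N=X(\1-\zeta R)^{-1}Y$, integrate over $\zeta$, and apply \eqref{scalar} with
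$x=X^\dagger u$ and $y=Yw$. Since $\E\|X^\dagger u\|^{1/2}\le\|X\|_2^{1/2}$ and
$\E\|Yw\|^{1/2}\le\|Y\|_2^{1/2}$, this proves \eqref{weak}.

\end{document}
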